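\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\sV}{\mathsf V}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dive}{div}

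\begin{document}
\title{Non-uniqueness in all super-critical spaces\\ for hyper-dissipative Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We consider the unforced Navier--Stokes equations with dissipation $(-\Delta)^\alpha$ on $\T^d$, $d\ge2$. The exponent satisfies $(1-c_*)\frac{d+2}2<\alpha<\frac{d+2}2$, where $c_*>0$ is an absolute constant. We prove that the generalized Lady\v{z}enskaya--Prodi--Serrin condition is sharp at every point of the critical set, and not only at its endpoints. Every smooth datum has a continuum of weak solutions, each of which lies in all super-critical spaces $L^\gamma_tW^{s,p}_x$ at once. Each solution is unbounded near exactly one space-time point, which can be prescribed. In the sub-critical spaces uniqueness holds. The proof does not use convex integration. It rests on the construction of a nonzero forward self-similar solution which has zero initial datum and is smooth for positive times. In two dimensions the result covers $\alpha$ close to $2$; the case $\alpha=1$ is not settled here.

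\tableofcontents

\section{Introduction and main results}

\subsection{Background}
We study the Cauchy problem
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_tu+(-\Delta)^\alpha u+\dive(u\otimes u)+\nabla\mathsf P=0,\\
\dive u=0,\\
u|_{t=0}=u_0,
\end{array}\right.
\end{equation}
on $\T^d=\R^d/\Z^d$ or on $\R^d$, where $d\ge2$. Throughout the paper,
\begin{equation}\label{standing}
\frac{d+2}4<\alpha<\frac{d+2}2 .
\end{equation}
In this range every divergence-free $u_0\in L^2(\T^d)$ has a unique global Leray--Hopf solution. It is smooth for $t>0$, and up to $t=0$ when $u_0$ is smooth; see Lions \cite{Lions} and Wu \cite{Wu}.

The system is invariant under $u\mapsto\lambda^{2\alpha-1}u(\lambda^{2\alpha}t,\lambda x)$. A triplet $(s,\gamma,p)\in[0,\infty)\times[1,\infty]\times[1,\infty]$, or the corresponding space $L^\gamma_tW^{s,p}_x$, is called \emph{critical} if it satisfies the generalized Lady\v{z}enskaya--Prodi--Serrin (gLPS) condition
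\begin{equation}\label{gLPS}
\frac{2\alpha}\gamma+\frac dp=2\alpha-1+s.
\end{equation}
It is \emph{sub-critical} if the left side is smaller than the right side, and \emph{super-critical} if it is larger.

\subsection{Summary of uniqueness and non-uniqueness results}
Uniqueness of distributional solutions in critical and sub-critical Lebesgue spaces goes back to Fabes, Jones and Rivi\`ere \cite{FJR}. Periodic and hyper-dissipative versions are given in \cite{CL22,LQZZ,DL}.

The first non-unique weak solutions of the unforced Navier--Stokes equations with finite kinetic energy are due to Buckmaster and Vicol \cite{BV}. For $\alpha=1$, Cheskidov and Luo showed that \eqref{gLPS} is sharp at the endpoint $p=\infty$ \cite{CL22}, and at the endpoint $\gamma=\infty$ when $d=2$ \cite{CL23}. Sharpness at both endpoints was then proved by Li, Qu, Zeng and Zhang \cite{LQZZ} for $d=3$, $\alpha\in[\frac54,2)$, and by Du and Li \cite{DL} for $d=2$, $\alpha\in[1,\frac32)$. These two papers obtain non-uniqueness when
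\begin{equation}\label{old}
s+2\alpha-1<\max\Big\{\frac{4\alpha-2-d}\gamma+\frac dp,\ \frac{2\alpha}\gamma+\frac{2\alpha-2}p\Big\}.
\end{equation}
The same region is announced in \cite[Remark 1.6]{DL} for all $d$ and $\alpha\in[\frac{d+2}4,\frac{d+1}2)$. Its closure contains no critical triplet with $\gamma,p<\infty$.

Inverse cascades give another route to non-uniqueness. They were used for rough data in \cite{CP} and, in the hyper-dissipative case, in \cite{CLY}. Cheskidov, Dai and Palasek \cite{CDP25} used them for smooth data and $\alpha=1$. Their solutions are singular at a single time and lie on the borderline of $L^2_tL^\infty_x$. For a dyadic model, the corresponding phenomenon at higher intermittency is established in \cite{CDP26}.

Non-uniqueness away from the endpoints, up to the critical line, has been obtained when a singularity is supplied from outside. It is supplied by a force in \cite{ABC,MS}. For the three-dimensional equations with $\alpha=1$, it is supplied by the initial datum in the computer-assisted work \cite{HWY}, which follows the program of \cite{JS}, and in the analytic construction of Hou, Qin, Song and Zhang \cite{HQSZ}.

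\subsection{Statement of the problem}
The following is Question 2 of \cite{DL}, stated here in general dimension. For $\alpha=1$ and $s=0$, a positive answer was conjectured in \cite{CL22}.

\begin{Question}\label{Q}
Does uniqueness for \eqref{NS} fail in every super-critical space $L^\gamma_tW^{s,p}_x$?
\end{Question}

In \cite{DL} the region between \eqref{old} and \eqref{gLPS} is left open, and the obstruction is attributed to the $L^2_{t,x}$-criticality of convex integration. We answer Question \ref{Q} completely, with no force and with smooth data, when $\alpha$ lies in a fixed upper fraction of the interval \eqref{standing}.

\subsection{Self-similar solutions with zero data}
Suppose that $u_*(t,x)=t^{\frac1{2\alpha}-1}U(x/t^{\frac1{2\alpha}})$ is a solution with a smooth, integrable profile $U$. Then $u_*$ belongs to every super-critical space, by scaling alone. It therefore suffices to find such a solution whose initial datum is zero.

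For the semilinear heat equation, solutions of this kind were found by Haraux and Weissler \cite{HW}. They are related to the very singular solutions of \cite{BPT}. For scalar parabolic equations, such profiles are known to bifurcate from zero at critical exponents \cite{BK,GW}, and we borrow this idea.

The relevant linear mode for \eqref{NS} is the flow generated by a point stress. Its strength is the traceless part of $\iint u\otimes u\,dx\,dt$. This quantity is familiar from large-time asymptotics \cite{FM}, and it is also what passes from one scale to the next in \cite{HQSZ}. We look for a point-stress flow whose own Reynolds stress regenerates it.

In a fixed dimension this is a bifurcation problem at $\alpha=\frac{d+2}2$. When $d=2$ the quadratic coefficient vanishes, and the outcome depends on the sign of a cubic coefficient. We determine this sign by a reflection argument. In high dimensions no smallness of the solution is used. There we show that the nonlinear term is close to an operator of rank one near an explicit field, in a weighted space.

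\subsection{Notations}
We set
\begin{equation}\label{param}
\kappa=\frac1{2\alpha},\qquad \delta=(d+2)\kappa-1,\qquad \rho(t,x)=\frac{t^\delta}{(t^\kappa+|x|)^{d+1}}.
\end{equation}
By \eqref{standing}, $0<\delta<1$ and $\kappa<\frac12$. We write $\jb x=1+|x|$ and $a\odot b=\frac12(a\otimes b+b\otimes a)$. The Fourier transform is $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$. The symbol of the Leray projector is $\PP=\mathrm{Id}-\xi\otimes\xi/|\xi|^2$.

The notation $A\lesssim B$ means $A\le CB$; the dependence of $C$ is specified where it matters. We write $B^s_{p,q}$ for the Besov spaces and $\Delta_l$ for the Littlewood--Paley blocks. On $\T^d$, the block $\Delta_{-1}$ is the mean. We put $W^{0,p}=L^p$. For $s>0$ we only use the embeddings $B^s_{p,1}\subset W^{s,p}\subset B^s_{p,\infty}$, so any of the usual definitions of $W^{s,p}$ may be taken.

\subsection{Main results}

\begin{Definition}[Weak solution]
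Let $\mathbb D=\T^d$ or $\R^d$, and let $u_0\in L^2(\mathbb D)$ be divergence-free. A field $u\in L^2((0,T)\times\mathbb D)$ is a weak solution of \eqref{NS} if it is divergence-free and
\[
\int_0^T\!\!\int_{\mathbb D}u\cdot\big(\partial_t\varphi-(-\Delta)^\alpha\varphi+(u\cdot\nabla)\varphi\big)\,dx\,dt=-\int_{\mathbb D}u_0\cdot\varphi(0)\,dx
\]
for all divergence-free $\varphi\in C_c^\infty([0,T)\times\mathbb D)$.
\end{Definition}

\begin{Theorem}[Main theorem]\label{main}
There is an absolute constant $c_*\in(0,\frac12)$ with the following property. Let $d\ge2$ and
\begin{equation}\label{range}
(1-c_*)\frac{d+2}2<\alpha<\frac{d+2}2.
\end{equation}
Let $u_0\in L^2(\T^d)$ be divergence-free, let $v$ be its Leray--Hopf solution, and let $(t_0,x_0)\in(0,T)\times\T^d$. If $u_0$ is smooth, $t_0=0$ is also allowed. Then there is a weak solution $u$ with datum $u_0$ such that the following holds.

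\smallskip
$(i)$ Branching: $u=v$ on $[0,t_0]$, $u$ is smooth on $(t_0,T]\times\T^d$, and $\|u(t)\|_{L^2}\to\infty$ as $t\downarrow t_0$.

\smallskip
$(ii)$ One singular point: $u$ is unbounded near $(t_0,x_0)$, and for $t\in(t_0,T]$,
\[
|u-v|(t,x)\lesssim\frac{(t-t_0)^\delta}{\big((t-t_0)^\kappa+\operatorname{dist}(x,x_0)\big)^{d+1}}.
\]

$(iii)$ Regularity: for all $s\ge0$, $p\in[1,\infty]$ and $t\in(t_0,T]$,
\begin{equation}\label{rate}
\|(u-v)(t)\|_{W^{s,p}}\le C_{s,p}\,(t-t_0)^{-\kappa(2\alpha-1+s-\frac dp)}.
\end{equation}
In particular, $u-v\in L^\gamma_tW^{s,p}_x$ for every super-critical triplet $(s,\gamma,p)$.
\end{Theorem}

Together with the uniqueness theorem of Appendix \ref{appB}, this identifies the threshold.

\begin{Corollary}[Sharpness of the gLPS condition]\label{sharp}
Assume \eqref{range}, and let $u_0\in C^\infty(\T^d)$ be divergence-free.

$(i)$ If $(s,\gamma,p)$ is sub-critical, then \eqref{NS} has exactly one weak solution in $L^\gamma_tW^{s,p}_x$.

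$(ii)$ If $(s,\gamma,p)$ is super-critical, then \eqref{NS} has a continuum of weak solutions in $L^\gamma_tW^{s,p}_x$.
\end{Corollary}

Uniqueness also fails in several scale-invariant classes.

\begin{Corollary}[Critical spaces]\label{crit}
Assume \eqref{range}, and let $u_0$ be smooth. The solutions of Theorem \ref{main} belong to each of the following spaces:

$(i)$ $L^{\gamma,\infty}_tW^{s,p}_x$, for every critical triplet, where $L^{\infty,\infty}_t=L^\infty_t$;

$(ii)$ $L^\infty_tB^{\frac dp+1-2\alpha}_{p,1}$, for every $p\in[1,\infty]$;

$(iii)$ $C_tB^s_{p,q}$, for all $p,q\in[1,\infty]$ and all real $s<\frac dp+1-2\alpha$.
\end{Corollary}

All these results come from the following theorem on the whole space.

\begin{Theorem}[Self-similar solution with zero datum]\label{ss}
Assume \eqref{range}. There is a nonzero field $U$, which belongs to every $W^{k,p}(\R^d)$ and satisfies $|U(x)|\lesssim\jb x^{-d-1}$, such that
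\begin{equation}\label{ustar}
u_*(t,x)=t^{\kappa-1}U(x/t^\kappa)
\end{equation}
is a weak solution of \eqref{NS} on $\R^d$ with $u_0=0$, for every $T>0$.
\end{Theorem}

\subsection{Comments on main results}

{\bf (1) Sharpness along the whole critical set.}
To our knowledge, Theorem \ref{main} is the first result that covers the entire super-critical region for an unforced Navier--Stokes system with smooth data. Its proof also shows that, for any $\alpha$ in \eqref{standing}, one nonzero $L^2$ solution of the profile equation \eqref{profile} is enough to give all the conclusions above.

{\bf (2) The range of $\alpha$.}
We do not compute $c_*$. When $c_*(d+2)>1$, the range \eqref{range} overlaps the range $[\frac{d+2}4,\frac{d+1}2)$ of \cite[Remark 1.6]{DL}. It covers a fixed proportion of that range as $d\to\infty$. When $d=2$, it consists of exponents close to $2$. Thus we do not answer Question \ref{Q} for $d=2$ and $\alpha\in[1,\frac32)$.

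{\bf (3) Limits of the mechanism.}
A solution of the form \eqref{ustar} satisfies $\|u_*(t)\|_{L^2}^2=t^{\delta-1}\|U\|_{L^2}^2$. Square integrability forces $\delta>0$, and the energy equality for $t>0$ forces $\delta<1$. So such solutions can exist only in the range \eqref{standing}. In particular, the classical case $\alpha=1$ needs a different mechanism.

\medskip
The paper is organized as follows. Section \ref{S2} introduces the profile equation and states the two main propositions. Profiles are constructed in a fixed dimension in Section \ref{S3}, and in high dimensions in Section \ref{S4}. Section \ref{S5} inserts a profile into a periodic flow. The main results are proved in Section \ref{S6}. Appendix \ref{appA} collects analytic tools, and Appendix \ref{appB} proves uniqueness in the sub-critical spaces.

\section{The profile equation and the main propositions}\label{S2}

\subsection{The profile equation}
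Let $K_t$ be the kernel of $e^{-t(-\Delta)^\alpha}\PP\dive$ on $\R^d$, and put $K=K_1$. For a symmetric matrix field $F$ we have $\widehat{K_t*F}=ie^{-t|\xi|^{2\alpha}}\PP\hat F\xi$. The bounds that we use for $K_t$ are stated in Lemma \ref{kernel}. Define
\[
\cB F(t)=-\int_0^tK_{t-\tau}*F(\tau)\,d\tau .
\]
Since $K_t\in L^1(\R^d)$, this formula also applies to periodic $F$. If $u\in L^2_{t,x}$ satisfies
\begin{equation}\label{mild}
u=e^{-t(-\Delta)^\alpha}u_0+\cB(u\otimes u),
\end{equation}
then $u$ is a weak solution, as one sees by taking the Fourier transform in $x$. On $\T^d$ the converse follows by testing with divergence-free trigonometric fields.

Put $D_\tau F=\tau^{-d\kappa}F(\cdot/\tau^\kappa)$. For $u_*$ as in \eqref{ustar} we have $(u_*\otimes u_*)(\tau)=\tau^{\delta-1}D_\tau(U\otimes U)$. By scaling, the equation $u_*=\cB(u_*\otimes u_*)$ is therefore equivalent to
\begin{equation}\label{profile}
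U=\cS(U\otimes U),\qquad \cS F:=-\int_0^1\tau^{\delta-1}K_{1-\tau}*D_\tau F\,d\tau .
\end{equation}
Note that $\|K_t\|_{L^1}\lesssim t^{-\kappa}$ and $\|K_t\|_{L^2}\lesssim t^{-(1+\delta)/2}$. Hence $\cS$ maps $L^1$ into $L^1\cap L^2$. In Fourier variables,
\begin{equation}\label{Shat}
\widehat{\cS F}(\xi)=-i\int_0^1\tau^{\delta-1}e^{-(1-\tau)|\xi|^{2\alpha}}\,\PP\hat F(\tau^\kappa\xi)\xi\,d\tau .
\end{equation}

\begin{Definition}[Profile]
A profile is a nonzero solution $U\in L^2(\R^d;\R^d)$ of \eqref{profile}.
\end{Definition}

The main results follow from the next two propositions.

\begin{Proposition}[Existence of profiles]\label{exist}
$(a)$ For each $d\ge2$ there is $\delta_d>0$ such that a profile exists whenever $0<\delta\le\delta_d$.

$(b)$ There is an absolute constant $\beta_0>0$ such that a profile exists whenever $\alpha<\frac{d+2}2$ and $d+3-2\alpha\le\beta_0d$.
\end{Proposition}

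\begin{Proposition}[Gluing]\label{glue}
Let $U$ be a profile, let $u_*$ be given by \eqref{ustar}, and let $v$ be a bounded vector field on $[0,1]\times\T^d$. There exist $T_1\in(0,1]$, $\lambda>0$ and a periodic field $w$ such that
\begin{equation}\label{weq}
w=\cB(w\otimes w+2v\odot w)\qquad\text{on }(0,T_1]\times\T^d
\end{equation}
and
\begin{equation}\label{wbound}
|w-u_*|\lesssim t^\lambda\rho+t^\delta\qquad\text{on }(0,T_1]\times Q,\quad Q=[-\tfrac12,\tfrac12)^d.
\end{equation}
\end{Proposition}

We call a field $U$ \emph{equivariant} if $U(gx)=gU(x)$ for all $g\in O(1)\times O(d-1)$. The operator $\cS$ commutes with orthogonal transformations. So $\cS(U\odot W)$ is equivariant when $U$ and $W$ are. Both parts of Proposition \ref{exist} are proved in this class. The starting point is the equivariant field
\begin{equation}\label{V}
V=-K(e_1\otimes e_1),\qquad\text{that is,}\qquad \hat V(\xi)=-i\,\xi_1e^{-|\xi|^{2\alpha}}\PP e_1 .
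\end{equation}

\subsection{Weighted estimates and regularity of profiles}

\begin{Lemma}[Weighted estimates]\label{weighted}
The following bounds hold with constants depending only on $d$.

$(i)$ If $|F|\le\jb x^{-d-1}$ and $0<\tau<1$, then
\[
|K_{1-\tau}|*|D_\tau F|\lesssim(1-\tau)^{-\kappa}\jb x^{-d-1}.
\]

$(ii)$ If $|F|\le\jb x^{-2d-2}$ and $0<\tau\le\frac12$, then, with $\bar F=\int F\,dx$,
\[
|K_{1-\tau}*D_\tau F-K\bar F|\lesssim\tau^\kappa\jb x^{-d-1}.
\]
\end{Lemma}

\begin{proof}
$(i)$ The convolution is at most $\|K_{1-\tau}\|_{L^\infty}\|F\|_{L^1}$, and also at most $\|K_{1-\tau}\|_{L^1}\|D_\tau F\|_{L^\infty}$. We use the first bound for $\tau\le\frac12$ and the second for $\tau\ge\frac12$. This settles the case $|x|\le1$.

Let $|x|\ge1$. For $|y|\le|x|/2$ we have $|K_{1-\tau}(x-y)|\lesssim|x|^{-d-1}$, and $\|D_\tau F\|_{L^1}\lesssim1$. For $|y|\ge|x|/2$ we have $|D_\tau F(y)|\lesssim|x|^{-d-1}$, and $\|K_{1-\tau}\|_{L^1}\lesssim(1-\tau)^{-\kappa}$.

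$(ii)$ The difference equals
\[
\int\big(K_{1-\tau}(x-y)-K_{1-\tau}(x)\big)D_\tau F(y)\,dy+(K_{1-\tau}-K_1)(x)\bar F.
\]
The last term is $O(\tau\jb x^{-d-1})$ by \eqref{K1}. The region $|y|\le\jb x/2$ contributes at most
\[
C\jb x^{-d-2}\int|y||D_\tau F(y)|\,dy\lesssim\tau^\kappa\jb x^{-d-2}.
\]
On the remaining region $|D_\tau F(y)|\le\tau^{(d+2)\kappa}|y|^{-2d-2}$. Estimating the two kernels separately there gives $C\tau^{(d+2)\kappa}\jb x^{-d-1}$.
\end{proof}

\begin{Lemma}[Regularity and decay]\label{reg}
Every profile $U$ belongs to $W^{k,p}(\R^d)$ for all $k\ge0$ and $p\in[1,\infty]$. Moreover, $|U(x)|\lesssim\jb x^{-d-1}$.
\end{Lemma}

\begin{proof}
Let $F=U\otimes U\in L^1$, and split the integral in \eqref{profile} at $\tau=\frac12$. The part $\tau\le\frac12$ belongs to every $W^{k,p}$.

Suppose that $U\in L^q$ with $q\ge2$. By Young's inequality, the part $\tau\ge\frac12$ belongs to $L^{\tilde q}$ whenever $\tilde q\ge q$ and $\frac1{\tilde q}>\frac2q-\frac{2\alpha-1}d$. Since $\frac{2\alpha-1}d>\frac12$, finitely many steps give $U\in L^1\cap L^\infty$. Next, $\|\nabla K_t\|_{L^1}\lesssim t^{-2\kappa}$ and $2\kappa<1$. So $U\in W^{k,1}\cap W^{k,\infty}$ implies $U\in W^{k+1,1}\cap W^{k+1,\infty}$. This proves the first claim.

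In particular, $\phi(R)=\sup_{|x|\ge R}|U(x)|$ tends to zero as $R\to\infty$. For $|x|\ge R$, split the convolution in \eqref{profile} at $|y|=R/2$. On the outer region, use $\|K_{1-\tau}\|_{L^\infty}$ if $\tau\le\frac12$ and $\|K_{1-\tau}\|_{L^1}$ if $\tau\ge\frac12$. This gives
\[
\phi(R)\lesssim R^{-d-1}+\big(\|U\|_{L^1(|y|\ge R/2)}+\phi(R/2)\big)\phi(R/2).
\]
Thus $\phi(R)\le CR^{-d-1}+2^{-d-2}\phi(R/2)$ for large $R$. Iterating this inequality shows that $R^{d+1}\phi(R)$ is bounded.
\end{proof}

\section{Profiles in a fixed dimension}\label{S3}

In this section we prove Proposition \ref{exist}$(a)$. All constants depend only on $d$. In particular, they are uniform as $\delta\to0$.

\subsection{Reduction to a scalar equation}
Let $X$ be the Banach space of equivariant fields with norm $\|U\|_X=\|\jb x^{d+1}U\|_{L^\infty}$. Then $\|V\|_X\lesssim1$. Define
\[
\cQ(U,W)=\int_{\R^d}(U_1W_1-U_2W_2)\,dx,\qquad
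\cT F=-\int_0^1\tau^{\delta-1}\big(K_{1-\tau}*D_\tau F-K\bar F\big)\,d\tau .
\]
Lemma \ref{weighted} gives
\begin{equation}\label{Tbound}
\|\cT(U\odot W)\|_X\lesssim\|U\|_X\|W\|_X .
\end{equation}
For $U\in X$, the matrix $\int U\otimes U\,dx$ is diagonal and its last $d-1$ entries are equal. It therefore differs from $\cQ(U,U)\,e_1\otimes e_1$ by a multiple of the identity. Since $\PP\xi=0$, the kernel $K$ annihilates the identity. Hence
\begin{equation}\label{split}
\cS(U\otimes U)=\delta^{-1}\cQ(U,U)\,V+\cT(U\otimes U).
\end{equation}

By \eqref{Tbound} and the contraction principle, there is $a_0>0$ such that for $|a|\le a_0$ the equation
\[
U_a=aV+\cT(U_a\otimes U_a)
\]
has a unique solution with $\|U_a\|_X\le2|a|\|V\|_X$. This solution depends continuously on $a$. With $W=\cT(V\otimes V)$, it satisfies $U_a=aV+a^2W+O(a^3)$ in $X$. Consequently,
\begin{equation}\label{expand}
\cQ(U_a,U_a)=a^2\cQ(V,V)+2a^3\cQ(V,W)+O(a^4).
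\end{equation}
By \eqref{split}, $U_a$ is a profile as soon as
\begin{equation}\label{scalar}
a\ne0\qquad\text{and}\qquad\cQ(U_a,U_a)=\delta a .
\end{equation}

\subsection{The quadratic coefficient}

\begin{Lemma}\label{quad}
We have
\[
\cQ(V,V)=\frac{d-2}{d(d+4)}\,(2\pi)^{-d}\int_{\R^d}|\xi|^2e^{-2|\xi|^{2\alpha}}d\xi .
\]
\end{Lemma}

\begin{proof}
Let $\theta=\xi/|\xi|$. By \eqref{V},
\[
|\hat V_1|^2-|\hat V_2|^2=|\xi|^2e^{-2|\xi|^{2\alpha}}\big(\theta_1^2(1-\theta_1^2)^2-\theta_1^4\theta_2^2\big).
\]
The spherical means of $\theta_1^2$, $\theta_1^4$, $\theta_1^6$ and $\theta_1^4\theta_2^2$ are, respectively,
\[
\frac1d,\qquad\frac3{d(d+2)},\qquad\frac{15}{d(d+2)(d+4)},\qquad\frac3{d(d+2)(d+4)}.
\]
So the mean of the bracket is $\frac{d^2-4}{d(d+2)(d+4)}$. Plancherel's theorem completes the proof.
\end{proof}

\subsection{The cubic coefficient in two dimensions}
When $d=2$ the quadratic coefficient vanishes. We need $\delta>0$ in \eqref{scalar}, so the next coefficient must be positive.

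\begin{Lemma}\label{cubic}
Let $d=2$. There is $c_0>0$ such that $\cQ(V,W)\ge c_0$ for all $\alpha\in(1,2)$.
\end{Lemma}

\begin{proof}
{\bf Step 1: Fourier representation.}
Let $\theta_\xi$ be the polar angle of $\xi$. Put $\xi^\perp=(-\xi_2,\xi_1)$ and $\eta\times\zeta=\eta^\perp\cdot\zeta$. Then \eqref{V} reads
\[
\hat V=i\xi^\perp\psi,\qquad\psi(\xi)=\tfrac12\sin(2\theta_\xi)\,e^{-|\xi|^{2\alpha}}.
\]
Write $\zeta=\xi-\eta$. Symmetrizing the convolution in $\eta$ and $\zeta$ gives
\[
\xi^\perp\cdot\widehat{V\otimes V}(\xi)\,\xi=-\frac1{2(2\pi)^2}\int(\eta\times\zeta)(|\zeta|^2-|\eta|^2)\,\psi(\eta)\psi(\zeta)\,d\eta .
\]
Since $\cQ(V,V)=0$, \eqref{split} gives $W=\cS(V\otimes V)$. We insert the last formula into \eqref{Shat}, rescale $\eta$ by $\tau^\kappa$, and use $4\kappa=1+\delta$. The result is $\hat W=i\xi^\perp\varphi$, where
\[
|\xi|^2\varphi(\xi)=\frac1{8(2\pi)^2}\int_0^1\!\!\int\tau^{2\delta}(\eta\times\zeta)(|\zeta|^2-|\eta|^2)\sin2\theta_\eta\sin2\theta_\zeta\;
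e^{-(1-\tau)|\xi|^{2\alpha}-\tau|\eta|^{2\alpha}-\tau|\zeta|^{2\alpha}}d\eta\,d\tau .
\]
By Plancherel's theorem,
\begin{equation}\label{QVW}
\cQ(V,W)=\frac1{(2\pi)^2}\int(\xi_2^2-\xi_1^2)\psi\varphi\,d\xi
=-\frac1{4(2\pi)^2}\int\sin4\theta_\xi\;e^{-|\xi|^{2\alpha}}|\xi|^2\varphi(\xi)\,d\xi .
\end{equation}
The resulting triple integral converges absolutely. Indeed, $|\eta\times\zeta|\,\big||\zeta|^2-|\eta|^2\big|\lesssim|\xi|^2(|\eta|^2+|\zeta|^2)$. So the integral in $(\xi,\eta)$ of the absolute value is $O(\tau^{2\delta-4\kappa})=O(\tau^{\delta-1})$.

\smallskip
{\bf Step 2: Averaging over rotations and dilations.}
Identify $\R^2$ with $\mathbb C$ and put
\[
\xi=re^{i\theta},\qquad\eta=\xi(\tfrac12-z),\qquad\zeta=\xi(\tfrac12+z),\qquad m=\tfrac14-z^2=|m|e^{i\phi}.
\]
Then $d\xi\,d\eta=r^3\,dr\,d\theta\,dz$, where $dz$ is area measure. Moreover,
\[
(\eta\times\zeta)(|\zeta|^2-|\eta|^2)=r^4\operatorname{Im}z^2=-r^4|m|\sin\phi,\qquad\theta_\eta+\theta_\zeta=2\theta+\phi\pmod{2\pi}.
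\]
The difference $\theta_\eta-\theta_\zeta$ does not depend on $\theta$. Hence
\[
\int_0^{2\pi}\sin4\theta\,\sin2\theta_\eta\sin2\theta_\zeta\,d\theta=-\frac12\int_0^{2\pi}\sin4\theta\cos(4\theta+2\phi)\,d\theta=\frac\pi2\sin2\phi .
\]
Set
\[
S=|\tfrac12-z|^{2\alpha}+|\tfrac12+z|^{2\alpha},\qquad
H(S)=\int_0^1\!\!\int_0^\infty\tau^{2\delta}r^7e^{-(2-\tau+\tau S)r^{2\alpha}}dr\,d\tau .
\]
The function $H$ is positive and decreasing. The map $z\mapsto m$ is two-to-one with Jacobian $4|m-\frac14|$, and $S=S(m)$ depends only on $m$. So \eqref{QVW} becomes
\begin{equation}\label{Qm}
\cQ(V,W)=\frac\pi{64(2\pi)^4}\int_{\mathbb C}|m|\sin^2\phi\,\cos\phi\;\frac{H(S(m))}{|m-\frac14|}\,dm .
\end{equation}

{\bf Step 3: Reflection.}
The two numbers $|\frac12\pm z|^2$ have product $|m|^2$ and sum $\frac12+2|m-\frac14|$. Therefore
\[
S(m)=2|m|^\alpha\cosh(\alpha h),\qquad\text{where}\quad\cosh h=\frac{\frac14+|m-\frac14|}{|m|}.
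\]
For fixed $|m|$, this is an increasing function of $|m-\frac14|$.

Let $\operatorname{Re}m>0$. The reflected point $-\bar m$ has the same modulus as $m$ and is farther from $\frac14$. Thus $H(S(-\bar m))\le H(S(m))$. The reflection preserves $\sin^2\phi$ and reverses the sign of $\cos\phi$. Pairing $m$ with $-\bar m$ in \eqref{Qm}, we obtain
\[
\cQ(V,W)\ge\frac\pi{64(2\pi)^4}\int_{\operatorname{Re}m>0}|m|\sin^2\phi\,\cos\phi\;H(S(m))\Big(\frac1{|m-\frac14|}-\frac1{|m+\frac14|}\Big)dm .
\]
The integrand is nonnegative. On the disc $|m-1-i|\le\frac12$ it has a positive lower bound that is independent of $\alpha\in(1,2)$.
\end{proof}

\subsection{Proof of Proposition \ref{exist}$(a)$}
Put $g(a)=\cQ(U_a,U_a)/a$ for $0<a\le a_0$, and $g(0)=0$. This function is continuous. Let $k=2$ if $d=2$, and $k=1$ if $d\ge3$. By \eqref{expand} and Lemmas \ref{quad} and \ref{cubic}, there are $a_1,c_1>0$, depending only on $d$, such that
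\[
g(a)\ge c_1a^k\qquad\text{for }0\le a\le a_1 .
\]
Let $0<\delta\le\delta_d:=c_1a_1^k$. By the intermediate value theorem, $g(a)=\delta$ for some $a\in(0,a_1]$. This is \eqref{scalar}. \qed

\section{Profiles in high dimensions}\label{S4}

In this section we prove Proposition \ref{exist}$(b)$. All constants are absolute. Put
\[
b=d+2-2\alpha=2\alpha\delta>0,\qquad\beta=\frac{1+b}d .
\]
We assume that $\beta$ is smaller than a suitable absolute constant. Then $d\ge1/\beta$ is large, $b/d$ is small, and $\frac d4\le\alpha\le d$.

We write $x=(x_1,x')$ and $\xi=(\xi_1,\xi')$, and we set
\[
R=|x'|,\qquad\sigma=|\xi|^{2\alpha},\qquad\sigma'=|\xi'|^{2\alpha},\qquad
\Pi=1+\sqrt d\,|\xi_1|+|\xi|+|\xi'|^{-1}+\sigma .
\]

\subsection{The weighted space and the approximate profile}
For a vector $a=(a_1,a')$ put $|a|_d=|a_1|+\sqrt d\,|a'|$. Let
\[
\|f\|_*^2=\int_{\R^d}R^{-b}|f|^2dx,\qquad\|U\|_\cH=\big\||U|_d\big\|_* .
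\]
We denote by $\cH$ the Banach space of equivariant fields with $\|U\|_\cH<\infty$.

For a nonnegative function $h\in L^2$, let $[h]$ be the $\|\cdot\|_*$ norm of its inverse Fourier transform. We shall use the following domination principle, for scalar or vector-valued $f$:
\begin{equation}\label{dom}
|\hat f|\le h\quad\Longrightarrow\quad\|f\|_*\le[h].
\end{equation}
To prove it, note that $R^{-b}$ is a positive superposition of the Gaussians $e^{-tR^2}$, $t>0$. For each of these,
\[
\int e^{-tR^2}|f|^2dx=\iiint\hat f(\xi_1,\xi')\cdot\overline{\hat f(\xi_1,\eta')}\;G_t(\xi'-\eta')\,d\xi'\,d\eta'\,d\xi_1,
\]
where $G_t$ is a positive Gaussian. This gives \eqref{dom}.

The same formula has two further consequences. The norm $\|f\|_*$ is unchanged when $\hat f$ is multiplied by a unimodular function of $\xi_1$. Also, $[\phi(\xi_1)g(\xi')]$ equals $\|\phi\|_{L^2(\R)}$ times a quantity that depends only on $g$.

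Define the equivariant fields $V^b$ and $\sV$ by
\[
\widehat{V^b}=|\xi'|^{-b}\hat V,\qquad N=\|V^b_1\|_*,\qquad\sV=V^b/N .
\]

\begin{Lemma}[Estimates of the approximate profile]\label{approx}
We have $0<N<\infty$ and
\begin{equation}\label{major}
\big[\Pi^8|\xi'|^{-b}e^{-\sigma}\big]\lesssim\sqrt d\,N .
\end{equation}
Moreover,
\begin{equation}\label{conc}
\Big\|\Big(1+\frac{d+\sqrt d\,|x_1|}R\Big)\sV\Big\|_\cH\lesssim1 .
\end{equation}
\end{Lemma}

\begin{proof}
For $\tau>0$ put $g_\tau=\jb{\sqrt d\,\xi_1}^{-1}|\xi'|^{2-b}e^{-\tau\sigma'}$. Then $0<[g_1]<\infty$. Dilating the variable $\xi'$ gives
\begin{equation}\label{gscale}
[g_\tau]=\tau^{-\kappa(2-b+\frac{d-1+b}2)}[g_1]=\tau^{-\frac{1+\kappa}2}[g_1].
\end{equation}
We compare both sides of \eqref{major} with $[g_1]$.

Let $\vartheta=\sqrt d\,|\xi_1|/|\xi'|$. Since $d$ is large, Bernoulli's inequality gives
\[
(\sigma/\sigma')^{1/4}\ge(1+\vartheta^2/d)^{d/16}\ge(1+\vartheta^2/96)^6 .
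\]
We also have $|\xi|\le1+\sigma$ and $|\xi'|^{-11}\le1+\sigma'^{-1/4}$. Together these bounds yield $\Pi^{11}\lesssim(1+\sigma)^{12}\sigma'^{-1/4}$. Hence
\[
\Pi^8|\xi'|^{-b}e^{-\sigma}\lesssim\sigma'^{-1/4}g_{1/2}=\frac1{\Gamma(\frac14)}\int_0^\infty\tau^{-3/4}g_{\frac12+\tau}\,d\tau .
\]
By \eqref{dom}, \eqref{gscale} and Minkowski's inequality, the left side of \eqref{major} is at most $C[g_1]$. In particular $N<\infty$.

On the slab $1\le\sqrt d\,|\xi_1|\le2$ we have $\sigma\le C_0(1+\sigma')$ with $C_0$ absolute. Since $|\xi|^2\le e^\sigma$, on this slab
\[
|\widehat{V^b_1}|=|\xi_1||\xi'|^{2-b}|\xi|^{-2}e^{-\sigma}\gtrsim d^{-1/2}|\xi'|^{2-b}e^{-2C_0\sigma'}.
\]
The phase of $\widehat{V^b_1}$ depends only on $\xi_1$. Therefore
\[
N=\big[|\widehat{V^b_1}|\big]\gtrsim d^{-1/2}[g_{2C_0}]\gtrsim d^{-1/2}[g_1].
\]
This proves \eqref{major}.

For \eqref{conc}, we have the pointwise bounds
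\[
|\PP e_1|_d\le1+\sqrt d\,\frac{|\xi_1|}{|\xi|}\le\Pi^2,\qquad|\partial_{\xi_1}\PP e_1|_d\lesssim\sqrt d\,\Pi,\qquad|\partial_{\xi_1}\sigma|\lesssim\sqrt d\,\Pi^4 .
\]
They give $\sqrt d\,|\hat V|_d+|\partial_{\xi_1}\hat V|_d\lesssim\Pi^7e^{-\sigma}$. Let $f$ denote either $\sV_1$ or $\sqrt d\,\sV'$. By \eqref{dom} and \eqref{major},
\[
\|f\|_*+\|\nabla_{x'}f\|_*+d^{-1/2}\|x_1\nabla_{x'}f\|_*\lesssim1 .
\]
Hardy's inequality \eqref{hardy} in the variable $x'$ now gives $d\,\|f/R\|_*+\sqrt d\,\|x_1f/R\|_*\lesssim1$.
\end{proof}

\subsection{Decomposition of the nonlinear term}
Define
\[
\ell(U,W)=\int_{\R^d}R^{-b}U_1W_1\,dx .
\]
Then $|\ell(U,W)|\le\|U\|_\cH\|W\|_\cH$ and $\ell(\sV,\sV)=1$.

\begin{Lemma}[Approximation by an operator of rank one]\label{rank}
The bilinear map $(U,W)\mapsto\cS(U\odot W)$, defined on $\cH\cap L^2$, extends continuously to a map $\cH\times\cH\to\cH\cap L^2$. There is a number $\Lambda>0$ such that
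\[
\cS(U\odot W)=\Lambda\big(\ell(U,W)\,\sV+\cE(U,W)\big),
\]
where
\begin{equation}\label{Ebound}
\|\cE(U,W)\|_\cH\lesssim\|U\|_\cH\|W\|_\cH,\qquad\|\cE(\sV,W)\|_\cH\lesssim\sqrt\beta\,\|W\|_\cH .
\end{equation}
\end{Lemma}

\begin{proof}
{\bf Step 1: Averaging over spheres.}
Let $U,W\in\cH\cap L^2$, and put $\mathbf n=x'/R$. By equivariance,
\[
F:=U\odot W=f_0\,e_1\otimes e_1+2f_1\,e_1\odot\mathbf n+f_2\,\mathbf n\otimes\mathbf n .
\]
Here the $f_k$ are functions of $(x_1,R)$, and $f_0=U_1W_1$. The functions $f_0$ and $f_2$ are even in $x_1$, and $f_1$ is odd. They satisfy $|f_k|\le d^{-k/2}|U|_d|W|_d$.

Let $j(y)$ be the mean of $e^{-iy\,\mathbf n\cdot e}$ over $\mathbf n\in\mathbb S^{d-2}$, where $e\in\R^{d-1}$ is a unit vector. The mean of $\mathbf n\,e^{-iy\,\mathbf n\cdot e}$ is $ij'(y)e$. The mean of $(\mathbf n\cdot e)\,\mathbf n\,e^{-iy\,\mathbf n\cdot e}$ is $-j''(y)e$.

We substitute $\tau=r^{2\alpha}$ in \eqref{Shat}, and use the identity $\PP(0,\xi')=-\xi_1\PP e_1$. This gives
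\[
\widehat{\cS F}(\xi)=-2i\alpha\,\PP e_1\int_{\R^d}I(x,\xi)\,dx,\qquad
I(x,\xi)=\int_0^1r^{b-1}e^{-(1-r^{2\alpha})\sigma}Z\,dr,
\]
where, with $y=rR|\xi'|$,
\[
Z=\xi_1\cos(r\xi_1x_1)\big(f_0\,j(y)+f_2\,j''(y)\big)+\frac{|\xi'|^2-\xi_1^2}{|\xi'|}\sin(r\xi_1x_1)\,f_1\,j'(y).
\]
Put $\Theta=\sqrt d\,|\xi_1|+|\xi|^2/|\xi'|$, so that $\Theta\lesssim\Pi^3$. The coefficients of $j$, $j'$ and $j''$ in $Z$ are each bounded by $d^{-1/2}\Theta\,|U|_d|W|_d$.

\smallskip
{\bf Step 2: The main term.}
Let $M=\int_0^\infty y^{b-1}j(y)\,dy$, which is positive by Lemma \ref{bessel}. We claim that
\begin{equation}\label{Iclaim}
I(x,\xi)=M(R|\xi'|)^{-b}\big(\xi_1e^{-\sigma}f_0+E(x,\xi)\big),
\end{equation}
where
\begin{equation}\label{err}
|E|\lesssim d^{-1/2}\,\omega(x)\,|U|_d|W|_d\,\Big(\Pi^3e^{-\sigma}+\Theta\int_0^1e^{-\tau\sigma}d\tau\Big)
\end{equation}
and
\[
\omega(x)=\sqrt\beta+\min\Big\{1,\ \sqrt\beta\,\frac{d+\sqrt d\,|x_1|}R\Big\}.
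\]
There are three contributions to $E$.

First, we replace $e^{-(1-r^{2\alpha})\sigma}$ by $e^{-\sigma}$. We have $r^b=(R|\xi'|)^{-b}y^b$, and \eqref{B2} gives $y^b(|j|+|j'|+|j''|)\lesssim\beta dM$. Furthermore,
\[
\int_0^1\big(e^{-(1-r^{2\alpha})\sigma}-e^{-\sigma}\big)\frac{dr}r=\kappa\int_0^1\big(e^{-(1-\tau)\sigma}-e^{-\sigma}\big)\frac{d\tau}\tau\lesssim\frac1d\int_0^1e^{-\tau\sigma}d\tau .
\]
For the last inequality, bound the integrand by $\sigma e^{-\sigma/2}$ if $\tau\le\frac12$, and by $2e^{-(1-\tau)\sigma}$ otherwise. So this contribution obeys \eqref{err} with $\beta$ in place of $\omega$.

Second, we discard the terms containing $j'$ and $j''$. We have $r^{b-1}dr=(R|\xi'|)^{-b}y^{b-1}dy$. By \eqref{B1}, these terms obey \eqref{err} with $\sqrt\beta$ in place of $\omega$.

Third, in the remaining term we remove the cosine and extend the integral to all $y>0$. By \eqref{B1},
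\begin{align*}
\Big|\frac1M\int_0^{R|\xi'|}y^{b-1}j(y)\cos\Big(\frac{y\xi_1x_1}{R|\xi'|}\Big)dy-1\Big|
&\le\frac1M\int_0^\infty y^{b-1}|j(y)|\min\Big\{2,\ \frac{y(1+|\xi_1x_1|)}{R|\xi'|}\Big\}dy\\
&\lesssim\min\Big\{1,\ \sqrt\beta\,d\,\frac{1+|\xi_1x_1|}{R|\xi'|}\Big\}\le\Pi^2\omega(x).
\end{align*}
Since $|\xi_1|\le d^{-1/2}\Pi$, this proves the claim.

\smallskip
{\bf Step 3: The estimate in $\cH$.}
Take $\Lambda=2\alpha MN$. The main term in \eqref{Iclaim} produces exactly $\Lambda\,\ell(U,W)\sV$. By \eqref{err},
\[
|\widehat{\cE(U,W)}|_d\lesssim\frac h{\sqrt d\,N}\int R^{-b}\omega\,|U|_d|W|_d\,dx,\qquad
h=|\xi'|^{-b}|\PP e_1|_d\Big(\Pi^3e^{-\sigma}+\Theta\int_0^1e^{-\tau\sigma}d\tau\Big).
\]
The function $h_0=|\xi'|^{-b}|\PP e_1|_d\,\Theta$ is homogeneous of degree $1-b$. By dilation,
\[
[h_0e^{-\tau\sigma}]=\tau^{-\kappa(1-b+\frac{d+b}2)}[h_0e^{-\sigma}]=\tau^{-1/2}[h_0e^{-\sigma}].
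\]
Hence $[h]\lesssim\sqrt d\,N$ by \eqref{major}. Now \eqref{dom} gives
\[
\|\cE(U,W)\|_\cH\lesssim\int R^{-b}\omega\,|U|_d|W|_d\,dx\le\|\omega U\|_\cH\|W\|_\cH .
\]
We have $\omega\le2$, and $\|\omega\sV\|_\cH\lesssim\sqrt\beta$ by \eqref{conc}. This proves \eqref{Ebound}.

Finally, $\sV\in L^2$. Also $h\in L^2$, because $\|h_0e^{-\tau\sigma}\|_{L^2}=\tau^{-(1-\delta)/2}\|h_0e^{-\sigma}\|_{L^2}<\infty$. So the bilinear map is bounded from $\cH\times\cH$ to $L^2$ as well, with a norm that depends on $d$ and $\alpha$. It extends by density.
\end{proof}

\subsection{Proof of Proposition \ref{exist}$(b)$}
On the ball $\|Y\|_\cH\le\beta^{1/4}$ define
\[
\Phi(Y)=\frac{\cE(\sV+Y,\sV+Y)}{\ell(\sV+Y,\sV+Y)}.
\]
We have $\|\sV\|_\cH\lesssim1$ and $\ell(\sV,\sV)=1$. So the denominator is at least $\frac12$ when $\beta$ is small. By \eqref{Ebound} and the symmetry of $\cE$,
\[
\|\Phi(Y)\|_\cH\lesssim\sqrt\beta,\qquad\|\Phi(Y)-\Phi(\tilde Y)\|_\cH\lesssim\beta^{1/4}\|Y-\tilde Y\|_\cH .
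\]
If $\beta\le\beta_0$ with $\beta_0$ small, then $\Phi$ has a fixed point $Y$.

The field $\tilde U=\sV+Y$ satisfies $\cS(\tilde U\otimes\tilde U)=\Lambda\,\ell(\tilde U,\tilde U)\,\tilde U$, and $\ell(\tilde U,\tilde U)\ge\frac12$. By Lemma \ref{rank}, $\tilde U$ belongs to $L^2$. So the extended map agrees at $\tilde U$ with the operator in \eqref{profile}. It follows that $U=\tilde U/(\Lambda\,\ell(\tilde U,\tilde U))$ is a profile. \qed

\section{Gluing a profile into a periodic flow}\label{S5}

In this section we prove Proposition \ref{glue}. Self-similar solutions were localized in related settings in \cite{JS,ABC2}. We assume neither smallness nor stability of $U$. Constants may depend on $d$, $\alpha$, $U$ and $\|v\|_{L^\infty}$.

\subsection{The linearized operator}
For $\lambda\ge0$ let $\cX_\lambda$ be the space of vector fields on $(0,\infty)\times\R^d$ with norm
\[
\|y\|_{\cX_\lambda}=\|t^{-\lambda}\rho^{-1}y\|_{L^\infty}.
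\]
Lemma \ref{weighted}$(i)$ and scaling give
\begin{equation}\label{Bbound}
\|\cB F\|_{\cX_\lambda}\lesssim B(\lambda)\,\|t^{1-\kappa-\lambda}\rho^{-1}F\|_{L^\infty},\qquad B(\lambda)=\int_0^1\tau^{\lambda+\delta-1}(1-\tau)^{-\kappa}d\tau,
\end{equation}
with an implicit constant independent of $\lambda$. By Lemma \ref{reg}, $|u_*|\lesssim\rho\le t^{\kappa-1}$. So the operator
\[
\cA y=\cB(2u_*\odot y)
\]
is bounded on $\cX_\lambda$, with norm $O(B(\lambda))$.

\begin{Lemma}\label{invert}
There is $\lambda\in(0,1-\kappa)$ such that $\mathrm{Id}-\cA$ is invertible on $\cX_\lambda$.
\end{Lemma}

\begin{proof}
Let $\mathcal Z$ be the space of complex vector fields on $[1,2)\times\R^d$ with norm $\|\jb x^{d+1}y\|_{L^\infty}$. For $n\in\Z$ and $t\in[1,2)$ put
\[
y^{(n)}(t,x)=2^{n(1-\kappa)}y(2^nt,2^{n\kappa}x).
\]
Both $\rho$ and $u_*$ are invariant under this scaling. Hence $\|y\|_{\cX_\lambda}$ is equivalent to $\sup_n2^{-n\lambda}\|y^{(n)}\|_{\mathcal Z}$, and
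\[
(\cA y)^{(n)}=\sum_{l\ge0}A_l\,y^{(n-l)} .
\]
Here $A_l:\mathcal Z\to\mathcal Z$ is the contribution of the times $\tau\in[2^{-l},2^{1-l})$ to $\cA y$ on $[1,2)$. Lemma \ref{weighted}$(i)$ gives $\|A_l\|\lesssim2^{-l\delta}$.

Each $A_l$ is compact. To see this, restrict the integration variable $\tilde x$ in the convolution to $|\tilde x|\le L$. Also multiply $K_{t-\tau}$ by a continuous cutoff which vanishes for $t-\tau\le1/L$ and equals one for $t-\tau\ge2/L$. By the decay of $U$ and Lemma \ref{weighted}$(i)$, the truncated operators converge to $A_l$ in norm as $L\to\infty$. By \eqref{K1}, the truncated kernel is a continuous $\mathcal Z$-valued function of $(\tau,\tilde x)$ on a compact set. So each truncated operator is a norm limit of operators of finite rank.

Next, $\mathrm{Id}-A_0$ is invertible. Indeed, $\cX_\mu$ induces an equivalent norm on $\mathcal Z$ for every $\mu\ge0$. In that norm $\|A_0\|\lesssim B(\mu)$, and $B(\mu)\to0$ as $\mu\to\infty$.

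We now use the analytic Fredholm theorem \cite{Steinberg}: if $A(z)$ is a holomorphic family of compact operators on a connected open set, and $\mathrm{Id}-A(z)$ is invertible at one point, then it is invertible outside a discrete set. We apply it to $A(z)=\sum_{l\ge0}z^lA_l$ on $|z|<1$.

It follows that there is $\lambda\in(0,1-\kappa)$ such that $(\mathrm{Id}-A(z))^{-1}$ is holomorphic near the circle $|z|=2^{-\lambda}$. Its Laurent coefficients $C_l$ satisfy $\sum_{l\in\Z}2^{-l\lambda}\|C_l\|<\infty$. So convolution with $(C_l)_{l\in\Z}$ is a bounded inverse of $\mathrm{Id}-\cA$ on $\cX_\lambda$. This inverse is real because $\cA$ is real.
\end{proof}

\subsection{Proof of Proposition \ref{glue}}
Fix $\lambda$ as in Lemma \ref{invert}. For $\|y\|_{\cX_\lambda}\le1$ and $t\le1$, put
\[
f=u_*+y,\qquad w=\sum_{n\in\Z^d}f(\cdot,\cdot+n),\qquad
\mathcal R(y)=\mathbf 1_Q\,(w\otimes w+2v\odot w)-f\otimes f .
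\]
We have $|f|\lesssim\rho$. On $Q$, the difference $r=w-f$ satisfies $|r|\lesssim t^\delta\lesssim\min\{1,\rho\}$, and
\[
\mathcal R(y)=2f\odot r+r\otimes r+2v\odot w .
\]
Outside $Q$ we have $\rho\lesssim1$ and $\mathcal R(y)=-f\otimes f$. So in both regions
\[
|\mathcal R(y)|\lesssim\rho,\qquad|\mathcal R(y)-\mathcal R(\tilde y)|\lesssim\rho\,\|y-\tilde y\|_{\cX_\lambda}.
\]
Also, $|y\odot\tilde y|\le t^{2\lambda+\kappa-1}\rho\,\|y\|_{\cX_\lambda}\|\tilde y\|_{\cX_\lambda}$.

Consider the map
\[
y\longmapsto(\mathrm{Id}-\cA)^{-1}\cB\big(\mathbf 1_{\{t\le T_1\}}(y\otimes y+\mathcal R(y))\big).
\]
By \eqref{Bbound}, its size and its Lipschitz constant on the unit ball of $\cX_\lambda$ are both $O(T_1^\lambda+T_1^{1-\kappa-\lambda})$. For small $T_1$ it therefore has a fixed point $y$.

We add the equation for $y$ to the equation $u_*=\cB(u_*\otimes u_*)$. Since $\cB F(t)$ depends only on times before $t$, we obtain
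\[
f=\cB\big(\mathbf 1_Q\,(w\otimes w+2v\odot w)\big)\qquad\text{for }t\le T_1 .
\]
Summing over the translates by $\Z^d$ gives \eqref{weq}. Since $w-u_*=y+r$, the bound \eqref{wbound} holds. \qed

\section{Proof of main results}\label{S6}

\noindent{\bf Proof of Theorem \ref{ss}.}
Under \eqref{range} we have $0<d+2-2\alpha<c_*(d+2)$ and $0<\delta<2c_*$. If $c_*\le\beta_0/4$, then Proposition \ref{exist}$(b)$ applies to all $d\ge2/\beta_0$. Only finitely many dimensions remain. After decreasing $c_*$, Proposition \ref{exist}$(a)$ applies to each of them.

So a profile $U$ exists throughout \eqref{range}. Lemma \ref{reg} gives its regularity and decay. The field $u_*$ satisfies \eqref{mild} with $u_0=0$. Finally, $\|u_*(t)\|_{L^2}^2=t^{\delta-1}\|U\|_{L^2}^2$ is integrable on $(0,T)$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Translate $(t_0,x_0)$ to $(0,0)$. Then $v$ is smooth for $t\ge0$. Let $w$ be given by Proposition \ref{glue}, extend it by zero to $t\le0$, and put $u=v+w$.

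By \eqref{wbound}, $|w|\lesssim\rho$ on $(0,T_1]\times Q$. This proves the case $k=0$ of the estimate
\begin{equation}\label{deriv}
\|\nabla^kw(t)\|_{L^p}\le C_k\,t^{-\kappa(2\alpha-1+k-\frac dp)},\qquad0<t\le T_1,\quad1\le p\le\infty .
\end{equation}
In particular $w\in L^2_{t,x}$. By \eqref{weq}, $u$ satisfies \eqref{mild} with the same datum as $v$. So $u$ is a weak solution.

Suppose that \eqref{deriv} holds up to order $k$, and put $F=w\otimes w+2v\odot w$. The Leibniz rule gives
\[
\|\nabla^kF(t)\|_{L^p}\lesssim t^{-\kappa(4\alpha-2+k-\frac dp)}.
\]
By \eqref{weq},
\[
\nabla^{k+1}w(t)=\nabla^{k+1}e^{-\frac t2(-\Delta)^\alpha}w(t/2)-\int_{t/2}^t\nabla K_{t-\tau}*\nabla^kF(\tau)\,d\tau .
\]
Since $\int_0^t\|\nabla K_\tau\|_{L^1}d\tau\lesssim t^{\kappa(2\alpha-2)}$, this gives \eqref{deriv} at order $k+1$.

For $0<s<k$ we have the interpolation inequality $\|w\|_{B^s_{p,1}}\lesssim\|w\|_{L^p}^{1-s/k}\|w\|_{W^{k,p}}^{s/k}$. It yields \eqref{rate} for $t\le T_1$.

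By \eqref{deriv} and the equation, $u$ is smooth on $(0,T_1]\times\T^d$. We continue it by the global smooth solution with datum $u(T_1/2)$. The two agree on $[T_1/2,T_1]$ by uniqueness of Leray--Hopf solutions. The bounds in $(ii)$ and $(iii)$ then hold up to the final time.

By \eqref{wbound}, as $t\downarrow0$,
\[
t^{\frac{1-\delta}2}\|w(t)\|_{L^2}\to\|U\|_{L^2}>0,\qquad t^{1-\kappa}\|w(t)\|_{L^\infty}\to\|U\|_{L^\infty}>0 .
\]
This completes the proof of $(i)$ and $(ii)$. Finally, a triplet is super-critical exactly when $\kappa(2\alpha-1+s-\frac dp)<\frac1\gamma$. In that case \eqref{rate} gives $u-v\in L^\gamma_tW^{s,p}_x$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{sharp}.}
The solution $v$ is smooth, so it lies in every space $L^\gamma_tW^{s,p}_x$. Part $(i)$ follows from Theorem \ref{unique}. For part $(ii)$, different points $(t_0,x_0)$ in Theorem \ref{main} give different solutions, because their singular points differ. \qed

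\medskip
\noindent{\bf Proof of Corollary \ref{crit}.}
For a critical triplet the exponent in \eqref{rate} is $-1/\gamma$. This gives $(i)$.

For $(ii)$ we keep the notation of the proof of Theorem \ref{main}. We have $w=\cB F$ and $\|F(\tau)\|_{L^1}\lesssim\tau^{\delta-1}$. Since $d+2-2\alpha=2\alpha\delta$, \eqref{K3} gives
\[
2^{l(\frac dp+1-2\alpha)}\|\Delta_lw(t)\|_{L^p}\lesssim2^{2\alpha\delta l}\int_0^te^{-c2^{2\alpha l}(t-\tau)}\tau^{\delta-1}d\tau
\lesssim\min\big\{(2^{2\alpha l}t)^\delta,(2^{2\alpha l}t)^{\delta-1}\big\}.
\]
The sum over $l\ge0$ is bounded uniformly in $t$, and $w$ has mean zero. This proves $(ii)$.

Each Fourier coefficient of $u$ is continuous in time, by \eqref{mild}. Together with $(ii)$, this gives $(iii)$. \qed

\begin{appendices}

\section{Analytic tools}\label{appA}

\begin{Lemma}[Kernel estimates]\label{kernel}
The following bounds hold uniformly for $\alpha$ in \eqref{standing}. For $k\ge0$,
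\begin{equation}\label{K1}
|\nabla^kK_t(x)|\le C_{d,k}\,(t^\kappa+|x|)^{-d-1-k},\qquad|t\,\partial_tK_t(x)|\le C_d\,(t^\kappa+|x|)^{-d-1}.
\end{equation}
Consequently $\|\nabla^kK_t\|_{L^p}\lesssim t^{-\kappa(d+1+k-d/p)}$. For $t\le1$, the same bound holds for the periodization of $K_t$. On $\T^d$, for $l\ge0$,
\begin{equation}\label{K3}
\|\Delta_lK_t*F\|_{L^p}\lesssim2^{l(d+1-\frac dp)}e^{-c2^{2\alpha l}t}\|F\|_{L^1}.
\end{equation}
\end{Lemma}

\begin{proof}
On $|\xi|\sim2^l$, $l\in\Z$, the derivatives of order $m$ of the symbol of $K_t$ are $O(2^{l(1-m)}e^{-c2^{2\alpha l}t})$. Integration by parts shows that the corresponding dyadic piece of $\nabla^kK_t$ is bounded by
\[
C_m\,2^{l(d+1+k)}e^{-c2^{2\alpha l}t}\jb{2^lx}^{-m}
\]
for every $m$. This gives \eqref{K3}. Summing over $l$ gives the first bound in \eqref{K1}. The second follows from the first and from $K_t(x)=t^{-(d+1)\kappa}K(x/t^\kappa)$.
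\end{proof}

We also use Hardy's inequality. If $0\le b<n-2$ and $f\in C^1(\R^n)\cap L^2(\R^n)$, then
\begin{equation}\label{hardy}
\int_{\R^n}|x|^{-b-2}|f|^2dx\le\frac4{(n-b-2)^2}\int_{\R^n}|x|^{-b}|\nabla f|^2dx .
\end{equation}
It follows from $\dive(x|x|^{-b-2})=(n-b-2)|x|^{-b-2}$ by integration by parts and the Cauchy--Schwarz inequality.

\begin{Lemma}[Moments of Bessel functions]\label{bessel}
Let $b>0$, and let $\beta=(1+b)/d$ be smaller than a suitable absolute constant. Let $j$ be the Fourier transform of the uniform probability measure on $\mathbb S^{d-2}$, viewed as a function of the radius. Then $M=\int_0^\infty y^{b-1}j(y)\,dy$ is positive, and with absolute constants,
\begin{align}
\int_0^\infty y^{b-1+l}|j^{(m)}(y)|\,dy&\lesssim(\sqrt\beta\,d)^l\beta^{m/2}M,&&l\in\{0,1\},\quad0\le m\le3,\label{B1}\\
\sup_{y>0}\,y^b|j^{(m)}(y)|&\lesssim\beta d\,M,&&0\le m\le2.\label{B2}
\end{align}
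\end{Lemma}

\begin{proof}
Put $j_n(y)=\Gamma(\nu+1)(2/y)^\nu J_\nu(y)$ with $\nu=\frac n2-1$, so that $j=j_{d-1}$. We use the following classical facts \cite{Watson}. The Bessel function satisfies $|J_\nu|\le1$, and $J_\nu>0$ on $(0,\nu]$. One has $j_n'(y)=-\frac yn\,j_{n+2}(y)$. For $0<a<\nu$,
\[
M_n(a):=\int_0^\infty y^{a-1}j_n(y)\,dy=\frac{2^{a-1}\Gamma(\frac n2)\Gamma(\frac a2)}{\Gamma(\frac{n-a}2)}.
\]

Suppose that $(1+a)/n$ is small. Stirling's formula gives
\[
\int_\nu^\infty y^{a-1}|j_n(y)|\,dy\lesssim\nu^a(2/e)^\nu,\qquad M_n(a)\gtrsim\nu^a\,n^{-1/2}(ca/n)^{a/2},
\]
with $c>0$ absolute. The first bound is exponentially smaller than the second, since $\frac an\log\frac na$ is small. As $j_n>0$ on $(0,\nu]$, we conclude that
\[
\int_0^\infty y^{a-1}|j_n|\,dy\le2M_n(a).
\]

We also have the recursions $M_n(a+2)=a(n-a-2)M_n(a)$ and $M_{n+2}(a)=\frac n{n-a}M_n(a)$. Therefore
\[
\int_0^\infty y^{b-1+q}|j_{d-1+2k}(y)|\,dy\lesssim(\sqrt\beta\,d)^qM,\qquad0\le k\le3,
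\]
for $q=0,2,4$. The cases $q=1,3$ follow by the Cauchy--Schwarz inequality.

The formula for $j_n'$ gives
\[
|j^{(m)}(y)|\lesssim\sum_{m/2\le k\le m}d^{-k}y^{2k-m}|j_{d-1+2k}(y)| .
\]
Since $\beta d\ge1$, we have $d^{-k}(\sqrt\beta\,d)^{2k-m}=\beta^{m/2}(\beta d)^{k-m}\le\beta^{m/2}$. This proves \eqref{B1}.

Finally, $y^b|j^{(m)}(y)|\le\int_y^\infty z^b|j^{(m+1)}(z)|\,dz$. So \eqref{B2} follows from \eqref{B1} with $l=1$.
\end{proof}

\section{Weak solutions in sub-critical spaces}\label{appB}

Results of the following type appear in \cite{FJR,CL22,LQZZ} and in \cite[Theorem B.1]{DL}. We include a short proof which applies to every sub-critical triplet, including those with $p<2$.

\begin{Theorem}[Uniqueness]\label{unique}
Assume \eqref{standing}, and let $(s,\gamma,p)$ be sub-critical. Then every weak solution $u\in L^\gamma_tW^{s,p}_x$ of \eqref{NS} on $\T^d$ coincides with the Leray--Hopf solution $v$ with the same datum.
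\end{Theorem}

\begin{proof}
Put $w=u-v$ and $F=w\otimes w+2v\odot w$. Then $w=\cB F$ by \eqref{mild}.

Suppose that $w=0$ on $(0,t_1)$; this is vacuous for $t_1=0$. Let $I=(t_1,t_1+h)\cap(0,T)$ with $h\le1$, and put $m=\|F\|_{L^1(I\times\T^d)}<\infty$. Since $|w|^2=u\cdot w-v\cdot w$,
\[
m\le\Big|\int_I\!\int u\cdot w\Big|+3\int_I\!\int|v||w| .
\]
By Lemma \ref{kernel}, $\|w\|_{L^1(I;L^2)}\lesssim h^{(1-\delta)/2}m$. So the last term is at most $Ch^{(1-\delta)/2}\|u_0\|_{L^2}\,m$.

By \eqref{K3} and Young's inequality in time,
\[
\|\Delta_lw\|_{L^{\gamma'}(I;L^{p'})}\lesssim2^{l(1+\frac dp)}\min\{h,2^{-2\alpha l}\}^{1-\frac1\gamma}\,m .
\]
Since $w$ has mean zero, this gives
\[
\Big|\int_I\!\int u\cdot w\Big|\lesssim m\,\|u\|_{L^\gamma(I;W^{s,p})}\sum_{l\ge0}2^{l(1+\frac dp-s)}\min\{h,2^{-2\alpha l}\}^{1-\frac1\gamma}.
\]
The terms of the sum are bounded by $2^{-\mu l}$, where $\mu=2\alpha-1+s-\frac{2\alpha}\gamma-\frac dp>0$. If $\gamma>1$, the sum tends to zero as $h\to0$. If $\gamma=1$, then $\|u\|_{L^1(I;W^{s,p})}$ tends to zero as $h\to0$, uniformly in $t_1$.

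Hence $m\le m/2$ for some $h>0$ that does not depend on $t_1$. So $m=0$, and $w=0$ on $I$. Finitely many such steps cover $(0,T)$.
\end{proof}

\end{appendices}

\end{document}
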